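\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}

\title{The ascending chain condition for small minimal log discrepancies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
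We prove Shokurov's ACC conjecture for minimal log discrepancies in a neighbourhood of zero, in every dimension and for arbitrary singularities. That is, given $d$ and a DCC set $I$, there is $\epsilon_0>0$ such that the minimal log discrepancies of $d$-dimensional lc pairs with coefficients in $I$ satisfy the ascending chain condition in $[0,\epsilon_0]$. More generally, the conjecture holds for all minimal log discrepancies that are computed by an lc place of a complement.
\end{abstract}

\maketitle

\section{Introduction}
The ground field is algebraically closed and has characteristic zero.

The minimal log discrepancy $\mld_x(X,B)$ of an lc pair at a point $x$, closed or not, is the least log discrepancy $a(E,X,B)$ of a prime divisor $E$ with centre $x$. Shokurov conjectured that these numbers satisfy the ascending chain condition (ACC) when the dimension is fixed and the coefficients of $B$ lie in a fixed DCC set. Landi \cite{La26} has proved that minimal log discrepancies are lower semicontinuous, so by \cite{Sh04} this conjecture alone now implies the termination of flips.

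Several recent theorems control small log discrepancies in all dimensions. Birkar \cite{Bi23b} and Birkar--Chen \cite{BC24} showed that if a Fano type log Calabi--Yau fibration is $\epsilon$-lc over a subvariety of its base, then the base is generalised $\delta$-lc along that subvariety. In \cite{OA26} it is shown that $\epsilon$-lc Fano contractions have klt complements of bounded index. In each case $\epsilon$ is replaced by a smaller unspecified number, so these results do not restrict the values that minimal log discrepancies can take. We prove that the small values behave as Shokurov predicted.

\begin{thm}\label{thm:main}
Given $d\in\N$ and a DCC set $I\subseteq[0,1]$, there is $\epsilon_0\in(0,1)$ such that the set of numbers $\mld_x(X,B)$, where
\begin{itemize}
\item $(X,B)$ is an lc pair of dimension $d$ and $x\in X$,
\item the coefficients of $B$ belong to $I$, and
\item $\mld_x(X,B)\leq\epsilon_0$,
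\end{itemize}
satisfies the ACC.
\end{thm}

Smallness is used only to ensure the following property.

\begin{defn}
A prime divisor $E$ over an lc pair $(X,B)$ is \emph{weakly special} if, near the generic point of its centre, it is an lc place of an lc pair $(X,B^+)$ with $B^+\geq B$.
\end{defn}

Koll\'ar components and divisors that compute lc thresholds are weakly special.

\begin{thm}\label{thm:special}
Fix $d\in\N$ and a DCC set $I\subseteq[0,1]$. Among the minimal log discrepancies of $d$-dimensional lc pairs with coefficients in $I$, those computed by a weakly special divisor satisfy the ACC.
\end{thm}

\begin{rem}
(1) The conjecture is known for surfaces \cite{Al93}, for toric pairs \cite{Bo97,Am06}, for exceptional singularities \cite{HLS19}, and for several classes of threefolds \cite{HLL22,Ka23}.

(2) Moraga \cite{Mo21} proved the ACC near zero for singularities of regularity one. Theorem \ref{thm:main} makes no assumption on the regularity, the index or the embedding dimension.

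(3) We do not prove the whole conjecture. Lemmas \ref{lem:bracket} and \ref{lem:rees} use the fact that the computing divisor is an lc place. The proof is not effective.
\end{rem}

In the language of \cite{BC24}, Theorem \ref{thm:main} is a gap statement. Recall that a pair is $\epsilon$-lc along a closed set $V$ if all divisors with centre in $V$ have log discrepancy at least $\epsilon$.

\begin{cor}\label{cor:gap}
Let $d,I,\epsilon_0$ be as in Theorem \ref{thm:main} and let $0<\epsilon\leq\epsilon_0$. There is $\epsilon'<\epsilon$, depending only on $d,I,\epsilon$, such that a $d$-dimensional lc pair with coefficients in $I$ which is $\epsilon'$-lc along a closed set $V$ is $\epsilon$-lc along $V$.
\end{cor}

We also obtain a form of special termination that does not assume termination in lower dimension.

\begin{cor}\label{cor:flips}
Let $d,I,\epsilon_0$ be as in Theorem \ref{thm:main}. In a sequence of flips of $d$-dimensional klt pairs $(X_i,B_i)$ with coefficients in $I$, only finitely many flipping loci contain a point $x$ with $\mld_x(X_i,B_i)\leq\epsilon_0$.
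\end{cor}

We describe the idea of the proof. Let $v$ compute the minimal log discrepancy. If Cartier indices at $x$ are bounded, there is little to prove. Otherwise we construct a second divisor whose log discrepancy exceeds that of $v$ by at most a negligible amount. Extracting it makes the singularity smaller, and an extremal choice gives a contradiction. In the toric case \cite{Bo97,Am06} the second divisor comes from Diophantine approximation. Valuations are also rounded in \cite{OA26}, where a bounded denominator is enough; here the denominator must be one. We first place a long ray of valuations in a convex chart, using a local form of the valuative independence theorem of Blum--Liu \cite{BL26}. Kronecker's theorem gives a valuation very close to a lattice point of the chart. We reach the lattice point by means of a derivation with small poles, whose existence follows from the fact that logarithmic forms are not exact.

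\section{Preliminaries}
Our notation for pairs and the MMP is that of \cite{KM98,BCHM10}.

\subsection{Sequences}
We argue by contradiction with a sequence of examples indexed by $i\in\N$; the ground field may depend on $i$. We fix a non-principal ultrafilter on $\N$, omit $i$ from the notation, and understand every assertion to hold for almost all $i$. A \emph{constant} is a number independent of $i$, and $c,C$ denote positive constants. The word \emph{bounded} and the symbols $O$, $o$, $\asymp$, $\lim$ refer to the ultrafilter. Thus an unbounded positive quantity tends to infinity.

We use the \emph{diagonal principle}: given countably many conditions, each checked index by index, if every finite set of them can be satisfied, then all can be satisfied at once.

\subsection{Valuations and forms}
Let $K$ be a function field of transcendence degree $d$ over a field $k$ of characteristic zero, and let $w$ be a quasi-monomial valuation of $K/k$. We call $z_1,\dots,z_d\in K$ \emph{coordinates at $w$} if their initial forms in $\gr_wK$ are algebraically independent over $k$. Equivalently, the $d\log z_j$ form a basis of the module over the valuation ring generated by all $d\log g$.

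By Hensel's lemma, coordinates identify the completion of $K$ with the field of series $\sum g_\gamma$, where $g_\gamma\in\gr_w^\gamma K$ and $\gamma\to\infty$, in such a way that each $z_j$ equals its initial form. We call $g=\sum g_\gamma$ the \emph{expansion} of $g$. If $p$ is a homomorphism from the value group to $\Z$, then the derivation $\sum p(w(z_j))\,z_j\partial/\partial z_j$ multiplies $g_\gamma$ by $p(\gamma)$.

For a rational $n$-canonical form $\Omega$, put $A_\Omega(\ord_S)=1+\frac1n\ord_S\Omega$ and extend $A_\Omega$ to quasi-monomial valuations as usual. The \emph{bracket} of $z=(z_1,\dots,z_d)$ is
$$\{z\}=(dz_1\wedge\dots\wedge dz_d)^{\otimes n}/\Omega\in K.$$
Put $\delta_w(z)=w(\{z\})-n\sum w(z_j)$. The form $\bigwedge d\log z_j$ has log poles, so
\begin{equation}\label{eq:defect}
\delta_w(z)+nA_\Omega(w)\geq0,
\end{equation}
with equality exactly when the $z_j$ are coordinates at $w$.

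\begin{lem}\label{lem:bracket}
Let $w$ be divisorial with $A_\Omega(w)=0$. Assume that the residue $\omega$ of $\Omega$ along $w$ satisfies $A_\omega\geq0$. Then any transcendence basis $z$ can be turned into coordinates at $w$ in $d$ steps, each of which replaces one $z_j$ by $\{z\}$ and does not increase $\delta_w$.
\end{lem}
\begin{proof}
Write bars for initial forms. Suppose that $\bar z_1,\dots,\bar z_e$ are algebraically independent, where $0\leq e<d$, and put $h=\{z\}$. We claim that $\bar h$ is transcendental over them.

Passing to a finite extension of $K$, we may assume $n=1$. Then
$$h\Omega=dz_1\wedge\dots\wedge dz_e\wedge d\phi,\qquad \phi=z_{e+1}\,dz_{e+2}\wedge\dots\wedge dz_d.$$
Expand in coordinates that contain $z_1,\dots,z_e$. Series are differentiated term by term, so the lowest terms give
$$\bar h\,\bar\Omega=d\bar z_1\wedge\dots\wedge d\bar z_e\wedge d\phi'$$
for a form $\phi'$ over the fraction field of $\gr_wK$. Here $\bar\Omega=d\log t\wedge\omega$, where $t$ is the initial form of a uniformiser, so $\bar\Omega$ has log poles on every model. If $\bar h$ were algebraic over $\bar z_1,\dots,\bar z_e$, then $\bar\Omega$ would induce an exact top form on the geometric generic fibre of $(\bar z_1,\dots,\bar z_e)$. But a non-zero form with log poles on a smooth projective variety is not exact on any open set \cite[Corollaire 3.2.13]{De71}. This proves the claim.

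Write $d\log h=\sum c_j\,d\log z_j$. By the claim, $w(c_j)\leq0$ for some $j>e$. Replacing $z_j$ by $h$ changes $\delta_w$ by $nw(c_j)$. After renumbering, $e$ has increased by one.
\end{proof}

\subsection{Germs}
Fix $n\in\N$.

\begin{defn}
A \emph{germ} $(X\ni x,\Lambda,P,v)$ consists of
\begin{itemize}
\item a $\Q$-factorial klt variety $X$ and a point $x$ of codimension $d\geq2$,
\item an lc pair $(X,\Lambda)$ with $n(K_X+\Lambda)\sim0$ near $x$,
\item an $\R$-divisor $P\geq0$ supported on $\Lambda$, and
\item a valuation $v=\ord_{E_0}$, where $E_0$ is an lc place of $(X,\Lambda)$ with centre $x$.
\end{itemize}
In a sequence of germs we require that $d$ is constant, that the coefficients of $P$ are bounded, and that $v(P)\asymp1$. A \emph{place} is a valuation $m\ord_S$, where $m\geq1$ is an integer and $S$ is an lc place of $(X,\Lambda)$ whose centre contains $x$. It is \emph{prime} if $m=1$.
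\end{defn}

At most $nd$ components of $\Lambda$ pass through $x$, by \cite[18.22]{Ko92}. The pair $(X,(1-\epsilon)\Lambda)$ is klt. So any finite set of places can be extracted on a $\Q$-factorial model which is of Fano type over $X$ \cite{BCHM10}.

Put $R=\mathcal O_{X,x}$ and $K=\operatorname{Frac}R$. Inequalities between valuations are meant on $R$. Choose a subfield $k\subset R$ over which the residue field is finite, and an $n$-canonical form $\Omega$ of $K/k$ with divisor $-n\Lambda$. If $z_1,\dots,z_d\in R$ are algebraically independent, then $h=\{z\}$ satisfies $\Div h\geq n\Lambda$, and each $h\,\partial/\partial z_j$ preserves $R$.

From now on, bars denote initial forms for $v$, and $\cA=\gr_vR$. Suppose that the $z_j\in R$ are coordinates at $v$, and let $\theta=\sum v(z_j)z_j\partial/\partial z_j$. Applying $\prod_{v(g)\leq j<\gamma}(\theta-j)$ to $g\in R$ removes the terms of degree less than $\gamma$. Therefore
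\begin{equation}\label{eq:eisenstein}
\bar h^{\,2(\gamma-v(g))}\,g_\gamma\in\cA .
\end{equation}
This is Eisenstein's classical argument.

A valuation $\nu$ of $\operatorname{Frac}\cA$ is \emph{homogeneous} if it is invariant under the grading action. Write $P=\sum p_j\Div g_j$ with $p_j\geq0$ and $g_j\in R$, each $\Div g_j$ being supported on $\Lambda$, and put
$$\ell(\nu)=\sum p_j\,\nu(\bar g_j).$$
For a place $w$ and a homogeneous $\bar g\in\cA$, let $\bar w(\bar g)$ be the supremum of $w(g)$ over all lifts $g\in R$.

\begin{lem}\label{lem:rees}
{\rm(cf. \cite{BL26})}
\begin{enumerate}
\item The ring $\cA$ is finitely generated, $S_2$, and at worst nodal in codimension one. The form $\bar\Omega$ has no zeros on its normalisation, and the conductor divisors are lc places of $\bar\Omega$.
\item Given finitely many places $w_j$, each homogeneous $\bar g\in\cA$ has a lift $g$ with $w_j(g)=\bar w_j(\bar g)$ for all $j$.
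\item For a place $w$, the function $\bar w$ is the minimum of finitely many homogeneous $\Z$-valued valuations $\nu$, called its \emph{branches}. They satisfy $A_{\bar\Omega}(\nu)=0$ and $\ell(\nu)=w(P)$.
\item Let $\nu\geq\bar w$ be a homogeneous $\Z$-valued valuation. Suppose that $f_1,\dots,f_d\in R$ satisfy $w(f_j)=\nu(\bar f_j)$ and that the $\bar f_j$ are coordinates at $\nu$. Then $w(g)=\min_\gamma\nu(g_\gamma)$ for all $g\in R$, where $g$ is expanded at $v$ in the coordinates $f_j$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $w_0=v$ and let $w_1,\dots,w_s$ be places. Put
$$\cX=\Spec\bigoplus_{\mu\in\Z^{s+1}}\{g\in R: w_j(g)\geq\mu_j\text{ for all }j\}\,\sigma_0^{-\mu_0}\cdots\sigma_s^{-\mu_s}.$$
This algebra is normal, and it is finitely generated by \cite{BCHM10}. The morphism $\cX\to X\times\mathbb A^{s+1}$ is an isomorphism where $\prod\sigma_j\neq0$. The divisor $\cX_j=\Div\sigma_j$ is prime, and its valuation is the Gauss extension of $w_j$ with $\sigma_j$ of value one. So $\cX_j$ is an lc place of $\Lambda+\sum\Div\sigma_j$ on $X\times\mathbb A^{s+1}$. Hence $(\cX,\Lambda_{\cX}+\sum\cX_j)$ is lc, where $\Lambda_\cX$ is the birational transform. Decreasing the boundary downstairs slightly shows that $\cX$ is of klt type, hence Cohen--Macaulay. By \cite[18.22]{Ko92} the $\cX_j$ meet properly. Taking $s=0$ and using adjunction gives (1).

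For (2), consider the rational function $\bar g\prod_{j\geq1}\sigma_j^{-\bar w_j(\bar g)}$ on $\cX_0$. It is regular outside the intersections of $\cX_0$ with two other $\cX_j$. As $\cX_0$ is $S_2$, it is regular, and lifting it to $\cX$ gives $g$.

Now let $s=1$ and $w_1=w$. At the generic point of a component $W$ of $\cX_0\cap\cX_1$, the classification of lc surface germs shows that $\cX$ is smooth, that $\sigma_0,\sigma_1$ are parameters, and that $\Lambda_\cX=0$. The branches are the restrictions to $\cA$ of the valuations $\ord_W$ of $\cX_0$. Then (3) follows from adjunction and the $S_2$ property.

In (4), extend $\nu$ to $\cX_0$ by giving $\sigma_1$ the value one. The functions $\tilde f_j=f_j\sigma_0^{-v(f_j)}\sigma_1^{-w(f_j)}$ have algebraically independent residues, so this extension is some $\ord_W$. The completed local ring of $\cX$ along $W$ is $k(W)[[\sigma_0,\sigma_1]]$, with a coefficient field that contains the $\tilde f_j$. The derivation $\sigma_0\partial/\partial\sigma_0$ restricts to $\sum v(f_j)f_j\partial/\partial f_j$ on $K$. So the expansion of $g$ is its expansion in powers of $\sigma_0$. Since $w(g)$ is the order of $g$ in $\sigma_1$, we get (4).
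\end{proof}

\subsection{The exceptional divisor}
Let $E$ be the normalisation of $\operatorname{Proj}\cA$, and let $\omega$ be the residue of $\Omega$ on $E$. A non-zero homogeneous $\bar g\in\gr_vK$ has a $\Q$-Cartier $\Q$-divisor $D(\bar g)$ on $E$. This divisor is additive in $\bar g$, equals $\Div\bar g$ in degree zero, and is effective exactly when $\bar g$ is integral over $\cA$. If $t$ has degree one, then $H=D(t)$ is ample. We keep the same letters for pullbacks and traces on other models of $E$. Every homogeneous valuation has the form
$$\nu(\bar g)=\chi\deg\bar g+u(D(\bar g)),\qquad u=\nu|_{k(E)},$$
and we call $\chi$ its \emph{height}. Note that $\ell(\nu)\geq\chi\,v(P)$.

Put $B_E=-\frac1n\Div\omega$. Then $(E,B_E)$ is an lc pair. By Lemma \ref{lem:rees} (1), if $H$ has denominator $q$ along a prime divisor of $E$, then $B_E$ has coefficient at least $1-1/q$ there.

\begin{defn}
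The \emph{degree} of $v$ is $\deg v=H^{d-1}$, computed over the algebraic closure of $k$ in $k(E)$. A number $L\geq1$ is a \emph{scale} of $v$ if some resolution of $E$ carries a free and big divisor $M$ with $LH-M$ pseudo-effective. We say that $v$ is \emph{tame} if it has a bounded scale.
\end{defn}

For instance, $v$ is tame if there are $d-1$ functions of value zero, with algebraically independent residues, whose poles are bounded by a divisor $D\geq0$ on $X$ with $v(D)$ bounded. A tame $v$ stays tame on any higher model on which it is exceptional.

\subsection{Quoted results}
Besides the MMP, we use the ACC for lc thresholds \cite{HMX14}, the boundedness of $\epsilon$-lc Fano varieties \cite{Bi21}, and the following three results.

\begin{thm}[{\cite[Theorem 4.2]{Bi23a}}]\label{thm:birational}
Let $V$ be a projective $\epsilon$-lc variety and $N$ a nef and big $\R$-divisor with $N-K_V$ pseudo-effective. Suppose that $N$ is the sum of a pseudo-effective integral divisor and an effective divisor whose non-zero coefficients are at least one. Then $|\lfloor mN\rfloor|$ is birational for all $m\geq m(\dim V,\epsilon)$.
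\end{thm}

\begin{thm}[{\cite[Theorem 1.10]{HLS19}}]\label{thm:complements}
Fix a dimension and a DCC set. Let $Y$ be of Fano type over $X\ni x$, and let $(Y,B)$ be a pair of this dimension, with coefficients in this set, that has an lc $\R$-complement over $x$. Then over a neighbourhood of $x$ there is a convex combination $B^+=\sum a_jB_j\geq B$, with the $a_j>0$ in a fixed finite set, such that each $(Y,B_j)$ is lc and $n_0(K_Y+B_j)\sim0$ for a fixed $n_0$.
\end{thm}

\begin{thm}\label{thm:volume}
Let $X\ni x$ be a klt singularity of dimension $d$.
\begin{enumerate}
\item {\rm(\cite[Lemma 3.4]{Zh24})} If $x$ is closed, there is a valuation $v_0$ centred at $x$ such that $\lct_x(X;D)\geq c(d)\,a(v_0,X,0)/v_0(D)$ for every effective $\Q$-Cartier divisor $D$ through $x$.
\item {\rm(\cite{XZ21})} If $a(w,X,0)^d\operatorname{vol}(w)\geq c$ for all valuations $w$ centred at $x$, then every $\Q$-Cartier Weil divisor has index at most $d^d/c$ at $x$.
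\end{enumerate}
\end{thm}

Part (2) also holds when $x$ is not closed. Indeed, over the algebraic closure of the residue field the minimiser of the normalised volume is unique \cite{XZ21}, so its valuation ideals descend.

\section{Proof of main results}
We deduce everything from the following statement about germs.

\begin{thm}\label{thm:germs}
There is no sequence of germs such that, with $a=\lim v(P)$,
\begin{itemize}
\item each coefficient of $P$ is at least its own limit,
\item $v(P)<a$, and
\item $w(P)\geq a-o(1)$ for all places $w$ centred at $x$.
\end{itemize}
\end{thm}

\begin{lem}\label{lem:reduction}
Theorem \ref{thm:germs} implies that the set in Theorem \ref{thm:special} contains no bounded strictly increasing sequence.
\end{lem}
\begin{proof}
Take such a sequence, computed by weakly special divisors $E_0$. Passing to a dlt model, we may assume that $X$ is $\Q$-factorial and klt. By the DCC, we may assume that $E_0$ is exceptional. Let $Y\to X$ extract it, and let $B_Y$ be the birational transform of $B$. Apply Theorem \ref{thm:complements} to $(Y,B_Y+E_0)$ at a general closed point of the centre of $E_0$, and push the divisors $B_j$ and $B^+$ down to $X$.

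Let $\Lambda$ be the average of the $B_j$, and put $P=B^+-B$. The index of $K_X+\Lambda$ is bounded, $E_0$ is an lc place of $(X,\Lambda)$, and the coefficients of $P$ lie in an ACC set. For every place $w$ we have $w(P)=a(w,X,B)$. This contradicts Theorem \ref{thm:germs}.
\end{proof}

The next four lemmas construct new places of a sequence of germs. Let $L$ be a scale of $v$.

\begin{lem}\label{lem:sections}
Let $G\geq0$ be an integral divisor on a resolution of $E$, supported on lc places of $(E,B_E)$, with $LH-G$ pseudo-effective. Then there are $\mu\asymp L$ and boundedly many $\bar z_0,\dots,\bar z_m\in\cA_\mu$, with ratios $y_j=\bar z_j/\bar z_0$, such that
\begin{enumerate}
\item the $y_j$ generate $k(E)$, and $\cA_{\mu+1}\neq0$,
\item the bracket of $(y_1,\dots,y_{d-1})$ with respect to $\omega$ is non-zero and is one of the $y_j$, and
\item for each prime lc place $u$ of $(E,B_E)$, some $d-1$ of the $y_j$ are coordinates at $u$, and every $u(D(\bar z_j))$ is at least the coefficient of $u$ in $G$.
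\end{enumerate}
\end{lem}
\begin{proof}
Work on a high resolution $\tilde E$. For $\mu'\geq(2d+2)L$ the divisor $\mu'H-G-2dM$ is big. By Nadel vanishing, $|K_{\tilde E}+\lceil\mu'H\rceil-G|$ is birational.

Let $\phi_1,\dots,\phi_n$ be top forms in such systems, for integers $\mu_1,\dots,\mu_n$, and put $\bar g=t^{\sum\mu_j}\phi_1\cdots\phi_n/\omega$. Let $u$ be a prime divisor of $E$ along which $H$ has denominator $q$. Then $A_{\phi_j}(u)+\mu_ju(H)$ is positive, hence at least $1/q\geq A_\omega(u)$. So $D(\bar g)\geq0$, and $\bar g$ vanishes along the conductor. Thus $\bar g\in\cA$ by Lemma \ref{lem:rees} (1). The same computation shows that $D(\bar g)\geq G$ along lc places. Varying $\phi_1$ and $\mu_1$ gives boundedly many elements satisfying (1).

If $\bar g_0,\dots,\bar g_{d-1}\in\cA$ have the same degree, the bracket of the ratios $\bar g_j/\bar g_0$ is a non-zero scalar times $\{\bar g\}/\bar g_0^{\,nd}$. Here $\{\bar g\}\in\cA$, and $u(D(\{\bar g\}))\geq n\sum u(D(\bar g_j))$ for lc places $u$, by \eqref{eq:defect}. Adjoin all non-zero brackets of ratios, do this $d-1$ times, and pass to a common denominator. Then (2) holds, and (3) follows from Lemma \ref{lem:bracket}.
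\end{proof}

Fix such sections. Fix also a field $k\subseteq\kappa\subset k(E)$, algebraically closed in $k(E)$, with $e=\operatorname{trdeg}_\kappa k(E)>0$. Assume that on the corresponding generic fibre
\begin{equation}\label{eq:fibre}
H^e=O(L^{-e}).
\end{equation}
A valuation is \emph{horizontal} if it is trivial on $\kappa$.

\begin{lem}\label{lem:model}
There is a bounded log smooth projective model $(F,\Sigma)$ of $k(E)/\kappa$ on which $H$ has degree $O(1/L)$. The divisor $\Sigma$ contains the supports of $\Div\omega$, of the $D(\bar z_j)$, and of the fractional part of $H$.
\end{lem}
\begin{proof}
The $y_j$ map the generic fibre birationally onto a subvariety of $\mathbb P^m_\kappa$ of degree at most $(\mu H)^e=O(1)$. Take a bounded resolution $F$, and let $\Sigma$ consist of the zeros and poles of the $y_j$. The degree of $H$ on $F$ is $O(\mu^{e-1}H^e)=O(1/L)$. By Lemma \ref{lem:sections} (2), the poles of $\omega$ lie in $\Sigma$. They have order at most $n$, so the zeros of $\omega$ have bounded degree. We add them to $\Sigma$.

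Let $\Theta\not\subset\Sigma$ be a prime divisor of $F$. If $\Theta$ is a divisor of $E$, then it is not in $B_E$, so $H$ and $D(\bar z_0)$ have integral coefficients along it.

If $\Theta$ is exceptional over $E$, we claim that its coefficient in $D(\bar z_0)$ is at least $1/d$. By Lemma \ref{lem:sections} (2), the map $(y_1,\dots,y_{d-1})$ is \'etale at the generic point of $\Theta$. So on a high resolution of $E$, the free part $M'\leq D(\bar z_0)$ of the system spanned by the $\bar z_j$ is big on $\Theta$ and does not contain $\Theta$. Now $H^0(K_\Theta+dM')\neq0$. By Kawamata--Viehweg vanishing there is a top form $\phi$ with $\Div\phi+\Theta+dM'\geq0$ that has a pole along $\Theta$. The divisor $D(\bar z_0^{\,nd}\phi^n/\omega)$ is effective on $E$, hence also along $\Theta$. This proves the claim.

The divisor $D(\bar z_0)$ has bounded degree on $F$, so its support now has bounded degree too. Add this support to $\Sigma$ and resolve.
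\end{proof}

Consider a stratum of $\Sigma$ cut out by lc places $u_1,\dots,u_r$ of $(E,B_E)$. Its \emph{cell} is the set of homogeneous valuations $\nu$ whose restriction to $k(E)$ is monomial at the stratum, with weights $c_1,\dots,c_r\geq0$. Put $|\nu|=\sum c_j$. Choose $t$ so that $D(t)$ is supported on $\Sigma$ near the generic point of the stratum. Then $(\nu(t),c_1,\dots,c_r)$ identifies the cell with $\R\times\R_{\geq0}^r$, and the lattice points are the $\Z$-valued valuations. There are boundedly many cells, and they contain all horizontal branches. On a cell the following hold.

\begin{itemize}
\item[(C1)] For homogeneous $\bar g\in\cA$, the function $\nu(\bar g)$ is a minimum of finitely many integral linear forms. Indeed, $\bar g/t^{\deg\bar g}$ has no poles off $\Sigma$ near the stratum.
\item[(C2)] The functions $\nu(\bar z_j)$ are linear. So is $\nu(\bar g)$ if $g\in R$ and $\Div g$ is supported on $\Lambda$. Indeed, $\bar g$ then divides a power of $\{\bar z_0,\dots,\bar z_{d-1}\}$, whose value is linear. In particular $\ell$ is linear.
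\item[(C3)] We have $\max_j|\nu(y_j)|\asymp|\nu|$, by Lemma \ref{lem:sections} (3). Since $H$ has degree $O(1/L)$ on $F$, every homogeneous $\bar g\in\cA$ satisfies
$$\big|\mu\,\nu(\bar g)-\nu(\bar z_0)\deg\bar g\big|\leq C|\nu|\deg\bar g.$$
\end{itemize}

\begin{lem}\label{lem:lift}
Let $u$ be a prime lc place of $(E,B_E)$ with $u(D(\bar g))=O(\deg\bar g/L)$ for all homogeneous $\bar g\in\cA$, and let $C_0$ be a constant. Let $\nu$ be a homogeneous $\Z$-valued extension of $u$ whose height $\chi$ exceeds a sufficiently large constant. Then there is a place $w$ with
$$\chi\,v(g)\leq w(g)\leq\nu(\bar g)\qquad(g\in R),$$
and the second inequality is an equality if $v(g)\leq C_0L$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:sections} there are coordinates $z$ at $v$ which lie in $R$ and have values $O(L)$. Put $h=\{z\}$. We may assume $v(h)\leq C_0L$. By \eqref{eq:eisenstein},
$$\nu(g_\gamma)\geq\chi\gamma-2(\gamma-v(g))\,u(D(\bar h))\geq\chi\,v(g)+(\chi-C)(\gamma-v(g)).$$
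So $w(g)=\min_\gamma\nu(g_\gamma)$ defines a $\Z$-valued valuation with the stated bounds. Its restriction to $k(z)$ corresponds to that of $\nu$ to $k(\bar z)$, and $w(h)=\nu(\bar h)$. Hence $w$ is divisorial and $A_\Omega(w)=A_{\bar\Omega}(\nu)=0$.
\end{proof}

Let $\mathcal N\subseteq\R_{>0}^{m+1}$ be a non-empty open cone. A branch of a place $S$ is \emph{minimal on $\mathcal N$} if it minimises $\sum N_j\nu(\bar z_j)$ among the branches of $S$, for every $N\in\mathcal N$. The next lemma is the main step.

\begin{lem}\label{lem:rounding}
Let $S$ be a place with a horizontal branch $\nu$ that is minimal on $\mathcal N$. Assume that $|\nu|>0$, that $S(P)=o(|\nu|)$, and that one of the following holds:
\begin{itemize}
\item[(a)] $L$ is bounded and $N_j\leq2N_{j'}$ for all $N\in\mathcal N$ and all $j,j'$;
\item[(b)] $\nu(\bar z_b)=\min_j\bar S(\bar z_j)$ for some index $b$.
\end{itemize}
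Then there are a place $v'$, a bounded number $\rho$ and lifts $z_j$ of the $\bar z_j$ with
$$v'(P)\leq v(P)+o(1),\qquad \tfrac14v\leq v'\leq(\rho+O(1/L))\,v,\qquad v'(z_j)\geq\rho\mu-O(1).$$
In case {\rm(a)}, given any constant $s_0$, we can arrange that $v'(f)>s_0v(f)$ for some $f\in R$. In case {\rm(b)}, we can arrange that $v'$ is not proportional to $v$.
\end{lem}
\begin{proof}
\textbf{Step 1: a convex chart.} Take a cell containing $\nu$. Lemma \ref{lem:lift}, applied to $u_1,\dots,u_r$, gives $\nu_1,\dots,\nu_r$ of bounded heights $\chi_j$, and places $w_1,\dots,w_r$. We choose them so that $\bar w_j=\nu_j$ on $\bar z_0,\dots,\bar z_m$. Put $(\nu_0,w_0)=(\deg,v)$ and $(\nu_\infty,w_\infty)=(\nu,S)$. Then $\nu_0,\dots,\nu_r$ is a basis of the lattice of the cell.

By Lemma \ref{lem:sections} (3), the $d\log\bar z_j$ span the logarithmic differentials at the stratum. So there are monomials $\bar f_1,\dots,\bar f_d$ in the $\bar z_j$, with exponents in $\mathcal N$, that are coordinates at every point of the cell. On these monomials $\bar w_j=\nu_j$ for all $j$, including $j=\infty$. Use Lemma \ref{lem:rees} (2) to lift them, and the $\bar z_j$, to elements $f_1,\dots,f_d$ and $z_0,\dots,z_m$ of $R$.

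Expand $g\in R$ at $v$ in the coordinates $f$. By Lemma \ref{lem:rees} (4), $w_j(g)=\min_\gamma\nu_j(g_\gamma)$ for all $j$. The value of $\{\bar f\}$ is linear on the cell, by \eqref{eq:defect}. So by \eqref{eq:eisenstein} and (C1), the value of each $g_\gamma$ is a minimum of integral linear forms on the cell. If $\pi=\sum\lambda_j\nu_j$ with all $\lambda_j\geq0$ and $\lambda_0>0$, it follows that $\tilde\pi(g)=\min_\gamma\pi(g_\gamma)$ defines a valuation, and
\begin{equation}\label{eq:chart}
\sum\lambda_jw_j(g)\leq\tilde\pi(g)\leq\pi(\bar g).
\end{equation}
The $f_j$ are coordinates at $\tilde\pi$. Moreover $\delta_{\tilde\pi}(f)\geq\sum\lambda_j\delta_{w_j}(f)\geq0$. So $A_\Omega(\tilde\pi)=0$ by \eqref{eq:defect}.

\textbf{Step 2: a lattice point close to the chart.} We have $\ell(\nu_0)\asymp1$, $\ell(\nu_j)=O(1)$ for $1\leq j\leq r$, and $\ell(\nu)=o(|\nu|)$. Hence the limits $\xi=\lim\nu/|\nu|$ and $\ell_0=\lim\ell$ exist in the basis $\nu_0,\dots,\nu_r$, and $\ell_0(\xi)=0$.

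Fix a small constant $\eta>0$. By Kronecker's theorem there are an arbitrarily large constant $s$ and an arbitrarily small constant vector $\zeta$, lying in the smallest rational subspace containing $\xi$, such that $s\xi+\zeta$ is integral and $\ell_0(\zeta)\leq0$. Put
$$\pi_\tau=\nu_0+s\xi+\zeta+\tau(\nu_1+\dots+\nu_r).$$
Then $\pi_0$ is a lattice point with $\ell(\pi_0)\leq v(P)+o(1)$, and
\begin{equation}\label{eq:split}
\pi_\tau=\frac{s-\eta}{|\nu|}\,\nu+\big(\nu_0+\eta\xi+\zeta+\tau(\nu_1+\dots+\nu_r)+o(1)\big).
\end{equation}
For each constant $\tau\in(0,1]$, the second summand has non-negative coordinates, and its $\nu_0$-coordinate is at least $\frac12$. So Step 1 gives a valuation $v_\tau=\tilde\pi_\tau$. For $g\in R$, the function $v_\tau(g)$ is a minimum of functions $\alpha+\beta\tau$ with $\alpha,\beta\in\Z$ and $\beta\geq\sum_{j=1}^rw_j(g)$. The point $\pi_0$ may lie just outside the chart, so we cannot simply put $\tau=0$. From now on, constants may depend on $s$.

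\textbf{Step 3: a parameter at which all slopes are small.} Put $\psi(\pi)=\pi(\bar z_0)-C_1|\pi|$, where $C_1$ is a large integer constant. For $l\geq0$ let
$$\cV_l=\{g\in R: w_j(g)\geq l\,\psi(\nu_j)\text{ for }j=0,\dots,r,\infty\}.$$
By (C3) and either (a) or (b), every $z_j$ lies in $\cV_1$. For $g\in\cV_l$ put
$$\hat v(g)=v(g)-l\mu+l,\qquad \hat v_\tau(g)=v_\tau(g)-l\,\psi(\pi_\tau)+l.$$
These are homogeneous valuations of the graded ring $\cV=\bigoplus\cV_l$. The function $\hat v_\tau(g)$ is concave and non-decreasing in $\tau$. By \eqref{eq:chart} and (C3),
$$\tfrac12\hat v\leq\hat v_\tau\leq C\hat v,$$
with $C$ independent of $\tau$. We claim that for each constant $\epsilon>0$ there are arbitrarily small irrational constants $\tau$ such that
\begin{equation}\label{eq:slope}
0\leq\tau\,\partial_\tau\hat v_\tau(g)\leq\epsilon\,\hat v_\tau(g)\quad\text{for all homogeneous }g\in\cV.
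\end{equation}

Let $\lambda(T)$ and $\lambda_\tau(T)$ be the colengths of $\{\hat v\geq T\}$ and $\{\hat v_\tau\geq T\}$ in $\cV$. Suppose that $g$ violates \eqref{eq:slope}. By concavity, $\hat v_{\tau/2}(g)\leq(1-\epsilon/2)\hat v_\tau(g)$. For large $T$, multiply by the least power of $g$ with $\hat v_\tau\geq T$. This gives
$$\lambda_{\tau/2}(T)\geq\lambda_\tau(T)+\lambda_{\tau/2}(\epsilon T/3).$$
If \eqref{eq:slope} fails for $J$ successive halvings of $\tau$, then $\lambda(2T)\geq J\lambda(\epsilon T/(3C))$ for all large $T$. But for each member of the sequence, $\lambda(T)$ grows at most like $T^{d+1}$. So $J\leq(6C/\epsilon)^{d+1}$, which proves the claim.

\textbf{Step 4: reaching the lattice point.} By \eqref{eq:defect}, the bracket of elements of $\cV_{l_1},\dots,\cV_{l_d}$ lies in $\cV_{n\sum l_j}$. The bracket of $z_0,\dots,z_{d-1}$ has $\hat v=nd$. So $\delta_{v_\tau}(z_0,\dots,z_{d-1})$ is bounded independently of $\tau$. By Lemma \ref{lem:bracket} there are coordinates $z'$ at $v_\tau$, homogeneous in $\cV$, such that $h=\{z'\}$ has $\hat v_\tau(h)\leq C$, with $C$ independent of $\tau$. This holds first for rational $\tau$. It extends to all $\tau$ by continuity, because only finitely many tuples $z'$ can occur.

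Take $\epsilon$ very small and $\tau$ as in \eqref{eq:slope}. The values of $v_\tau$ lie in $\Z+\tau\Z$. Put $p(\alpha+\beta\tau)=\alpha$, and let $\theta$ be the derivation attached to $p$ and $z'$. Say $h\in\cV_{l'}$. The derivation $h\theta$ preserves $R$, and $w(h\theta g)\geq w(g)+n\sum w(z'_j)$ for every place $w$, by \eqref{eq:defect}. So $h\theta$ maps $\cV_l$ to $\cV_{l+l'}$.

Let $0\neq g\in\cV_l$. Expand $g$ at $v_\tau$ in the coordinates $z'$, and subtract $l(\psi(\pi_\tau)-1)$ from all exponents. Let $\alpha_0,\alpha_1,\dots$ be the distinct values of $p$ on these exponents, in order of first appearance. Let $\gamma_0<\gamma_1<\cdots$ be the exponents at which they first appear, so that $\gamma_0=\hat v_\tau(g)$.

A polynomial of degree $j$ in $\theta$ removes all terms before the one of exponent $\gamma_j$, and keeps that term. The result is $g'/h^{2j}$ with $g'\in\cV_{l+2jl'}$. Applying \eqref{eq:slope} to $g'$ and to $h$ gives
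$$|\gamma_j-\alpha_j|\leq\epsilon(\gamma_j+Cj).$$
The integers $\alpha_0,\dots,\alpha_j$ are distinct, so $j\leq(1+\epsilon)\gamma_j+2\epsilon Cj$. Hence $j\leq4\gamma_j$, and $|\gamma_j-\alpha_j|\leq C\epsilon\gamma_j$ for all $j$.

In particular, $p$ is bounded below on the exponents of $g$. Let $v'(g)$ be its least value on the original exponents. Lowest $p$-homogeneous parts multiply, so $v'$ is a $\Z$-valued valuation. We have shown that
\begin{gather}
v'(g)-l\,\psi(\pi_0)+l=(1+O(\epsilon))\,\hat v_\tau(g)\qquad(g\in\cV_l),\label{eq:close}\\
v'(g)\leq v_\tau(g)-\tau\,\partial_\tau v_\tau(g).\label{eq:intercept}
\end{gather}
On $k(z')$ the valuation $v'$ is monomial with integer weights, so it is divisorial. By \eqref{eq:close}, the integer $\delta_{v'}(z')$ differs from $\delta_{v_\tau}(z')=0$ by $O(\epsilon)$. So it vanishes, and $v'$ is a place.

\textbf{Step 5: conclusion.} By \eqref{eq:close} with $l=0$ we have $v'\geq\frac12v_\tau\geq\frac14v$. If $g\in R$ and $\Div g$ is supported on $\Lambda$, then $w_j(g)=\nu_j(\bar g)$ for all $j$, because the $\nu_j$ are branches (see the proof of Lemma \ref{lem:rees}). Hence $v_\tau(g)=\pi_\tau(\bar g)$ by (C2) and \eqref{eq:chart}. So \eqref{eq:intercept} gives $v'(P)\leq\ell(\pi_0)\leq v(P)+o(1)$.

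Put $\rho=\pi_0(\bar z_0)/\mu$. The bound on $v'(z_j)$ follows from \eqref{eq:close}. By \eqref{eq:intercept} and (C3),
$$v'(g)\leq\pi_\tau(\bar g)-\tau\sum_{j=1}^r\chi_j\,v(g)\leq(\rho+O(1/L))\,v(g).$$

In case (a), all $\nu(\bar z_j)$ are non-negative and one is at least $c|\nu|$. So $\nu(\bar f_1)\geq c|\nu|\,v(f_1)$, with $c$ independent of $s$. Hence $v'(f_1)\geq\frac c2(s-\eta)\,v(f_1)$, and we take $s$ large.

In case (b), $v_\tau(z_b)=\pi_\tau(\bar z_b)$, and $\nu(\bar z_j)\geq S(z_j)\geq\nu(\bar z_b)$ for all $j$. By (C3), $\nu(\bar z_j/\bar z_b)\geq c|\nu|$ for some $j$. Then \eqref{eq:chart}, \eqref{eq:split} and \eqref{eq:close} give
$$v'(z_j)-v'(z_b)\geq c\eta-O(\|\zeta\|+\tau)-O(\epsilon),$$
where the first error term does not depend on $s$. This is positive for our choices. Since $v(z_j)=v(z_b)$, the place $v'$ is not proportional to $v$.
\end{proof}

We now show that Lemma \ref{lem:rounding} can be applied whenever Cartier indices are unbounded. Put $B=\Lambda-\beta P$ for a small constant $\beta>0$. We use the following remark twice.

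\begin{itemize}
\item[$(*)$] Let $X'\to X$ be a $\Q$-factorial model and $(X',\Gamma)$ an lc pair. Suppose that $\Gamma$ is at least the birational transform of $B$, and that $\lfloor\Gamma\rfloor$ contains all exceptional divisors. Then every component of $\lfloor\Gamma\rfloor$ through the centre of $v$ is a place.
\end{itemize}

Indeed, by the ACC for lc thresholds, the maximum of $\lfloor\Gamma\rfloor$ and the birational transform of $\Lambda$ is an lc boundary if $\beta$ is small. It is at least the crepant pullback of $\Lambda$, of which $v$ is an lc place. So the two agree near the centre of $v$.

\begin{lem}\label{lem:degree}
Suppose that $v$ is tame and $\deg v$ is unbounded. Then there is a germ $(X'\ni x',\Lambda',P',v)$, with $(X',\Lambda')$ crepant over $(X,\Lambda)$ and $P'$ the birational transform of $P$, such that
\begin{itemize}
\item $x'$ has codimension less than $d$,
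\item $v(P')=v(P)-o(1)$, and
\item some place $S$ of the new germ has $S(P')=0$.
\end{itemize}
\end{lem}
\begin{proof}
Put $\lambda=2(\deg v)^{-1/d}=o(1)$, and take a very large integer $T$, depending on $i$. Work over $\bar k$, on the extraction of $E_0$. Choose a general point $p$ on each geometric component of $E_0$, and let $w_p$ be the multiplicity at $p$. Counting conditions gives $f\in R\otimes\bar k$ that has $w_p(f)\geq T$ for all these $p$ and does not vanish to order $\lambda T$ along all of $E_0$.

Let $\mathfrak b$ be the ideal generated by all $f$ that have $w_p(f)\geq T$ for some such choice of points in a dense open set $U\subseteq E_0$. It is defined over $k$ and contains $\{v\geq T\}$. So it stabilises as $U$ shrinks, and we take the stable ideal. Then $v(\mathfrak b)\leq\lambda T$.

Let $G$ be the divisor of a general element of $\mathfrak b$, and let $C_1$ be a large constant. From a log resolution of $\mathfrak b$ and $B$, construct a $\Q$-factorial dlt model $X'$ of $(X,B+\frac{C_1}{T}G)$ as in \cite[Theorem 3.1]{KK10}. Thus $(X',B'+\frac{C_1}{T}G'+\Sigma')$ is dlt, where $B',G'$ are birational transforms and $\Sigma'$ is the reduced exceptional divisor. Its boundary is at most the crepant pullback of $B+\frac{C_1}{T}G$. Let $x'$ be the centre of $v$. By $(*)$, the components of $\Sigma'$ through $x'$ are places, and so
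$$\beta\,v(P')=a(v,X',B'+\Sigma')\geq\beta\,v(P)-C_1\lambda.$$
In particular $v$ is still exceptional, and we have a germ.

Suppose that $x'$ has codimension $d$. Let $\Phi$ be the exceptional part of the pullback of $G$. For a generator $f$ as above, with the $p$ general, $D_f=\Div f-\Phi$ is effective on $X'_{\bar k}$, and $w_p(D_f)\geq(1-\lambda)T$. Also $a(w_p,X',0)=a(v,X',0)+d-1$. This is bounded, because $R$ contains coordinates at $v$ of bounded values. At a geometric point over $x'$, Theorem \ref{thm:volume} (1) then gives a single valuation $v_0$ with $v_0(D_f)\geq cT\,a(v_0,X',0)$ for all these $f$. Here $c$ does not depend on $C_1$. The same inequality holds for $G'$, which contradicts the dlt property if $C_1>1/c$.

So the codimension drops. As $X$ is $\Q$-factorial, some component $S$ of $\Sigma'$ contains $x'$.
\end{proof}

\begin{lem}\label{lem:tame}
Suppose that $v$ is tame and that some Weil divisor has unbounded Cartier index at $x$. Then there are distinct places $S_1,S_2,\dots$, none proportional to $v$, and constants $C_1,C_2,\dots$, such that
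$$S_j(P)\leq v(P)+o(1)\qquad\text{and}\qquad\tfrac14v\leq S_j\leq C_jv.$$
\end{lem}
\begin{proof}
We first reduce to the case in which $\deg v$ is bounded and there are a place $S$ and an element $g\in R$ with
\begin{equation}\label{eq:far}
S(g)>0\qquad\text{and}\qquad S(P)=o\big(S(g)/v(g)\big).
\end{equation}
If $\deg v$ is unbounded, apply Lemma \ref{lem:degree} until it becomes bounded. The last germ satisfies \eqref{eq:far}. The conclusion for this germ implies the conclusion for the original one, because the pullback of $P$ exceeds $P'$ by an effective divisor of value $o(1)$ at $v$.

Suppose that $\deg v$ is bounded from the start. If $\lct_x(X,B;g)\geq c/v(g)$ for all $g$ in the maximal ideal, then every valuation $w$ centred at $x$ satisfies $w\leq C\,a(w,X,0)\,v$. Since $R$ contains coordinates at $v$ of bounded values, $\operatorname{vol}(v)\geq c$. Theorem \ref{thm:volume} (2) would then bound the Cartier indices. So for some $g$, the threshold $\lambda=\lct_x(X,B;g)$ satisfies $\lambda v(g)=o(1)$.

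Take a $\Q$-factorial dlt model of $(X,B+\lambda\Div g)$. As $X$ is $\Q$-factorial, some boundary component $S$ of coefficient one contains the centre of $v$. By $(*)$ it is a place, and $\beta S(P)=\lambda S(g)$. This gives \eqref{eq:far}, after changing $g$ if $S(g)=0$.

Now take $L$ bounded, $G=0$ in Lemma \ref{lem:sections}, and $\kappa$ the algebraic closure of $k$ in $k(E)$. Then \eqref{eq:fibre} holds and all branches are horizontal. Choose a cone $\mathcal N$ as in case (a) of Lemma \ref{lem:rounding} on which some branch $\nu$ of $S$ is minimal. The height of $\nu$ is at most $S(P)/v(P)$, so
$$S(g)/v(g)\leq\nu(\bar g)/v(g)\leq C\big(S(P)+|\nu|\big).$$
By \eqref{eq:far}, $|\nu|>0$ and $S(P)=o(|\nu|)$. Apply Lemma \ref{lem:rounding} with a rapidly increasing sequence of constants $s_0$.
\end{proof}

\begin{lem}\label{lem:wild}
Suppose that $x$ is closed and $v$ is not tame. Then there is a place $v'$, not proportional to $v$, such that
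$$v'(P)\leq v(P)+o(1),\qquad\tfrac14v\leq v'\leq Cv,$$
and $v$ is tame on the model that extracts $v'$.
\end{lem}
\begin{proof}
\textbf{Step 1: the scale.} A \emph{good model} of $E$ is a $\Q$-factorial $\frac1n$-lc variety $E'\to E$ whose exceptional divisors are lc places of $(E,B_E)$. To obtain one, take a dlt model and extract all divisors of log discrepancy less than $\frac1n$ over the underlying variety. A good model can be chosen to contain any finite set of lc places. Let $B_{E'}$ be the crepant boundary, and let $L(E')$ be the least $\lambda$ for which $K_{E'}+\lambda H$ is pseudo-effective.

The fractional part of $H$ is supported on $\Gamma=\Supp B_{E'}$, and $\Gamma\leq nB_{E'}\sim-nK_{E'}$. For an integer $\lambda>(2n+1)L(E')$, write
$$K_{E'}+\lambda H=\big(K_{E'}+\lfloor\lambda H\rfloor-\Gamma\big)+\big(\lambda H-\lfloor\lambda H\rfloor+\Gamma\big).$$
The first summand is pseudo-effective. As $H$ is semi-ample and big, $K_{E'}+\lambda H$ has a $\frac1{2n}$-lc minimal model. Apply Theorem \ref{thm:birational} there. Since $-nK_{E'}$ is linearly equivalent to an effective divisor, $v$ has a scale $O(1+L(E'))$. In particular $L(E')$ is unbounded.

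Conversely, let $(E',\Delta)$ be $\epsilon$-lc for a constant $\epsilon>0$. Suppose that the least $\lambda$ for which $K_{E'}+\Delta+\lambda H$ is pseudo-effective is positive. The MMP gives a birational contraction to a Mori fibre space such that this divisor is numerically trivial on the general fibre $F_0$. By \cite{Bi21}, $F_0$ is bounded, and $H$ has degree $O(1/\lambda)$ on it. Hence general points of $F_0$ are joined by rational curves of $H$-degree $O(1/\lambda)$. So every scale is at least $c\lambda$.

It follows that $L(E')\asymp L$ for all good models $E'$, where $L$ is a suitable scale.

Take $\Delta=0$ above. Then $H$ has positive degree $O(1/L)$ on $F_0$, and its fractional part has boundedly many components there. So there is a component $u$ of $B_{E'}$, meeting $F_0$, along which $H$ has unbounded denominator. This $u$ is an lc place. Restricting to $F_0$ shows that $u(D(\bar g))=O(\deg\bar g/L)$ for $\bar g\in\cA$.

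\textbf{Step 2: the fibration.} Call a family of free rational curves on a resolution of $E$ \emph{short} if its $H$-degree is $O(1/L)$. Choose boundedly many short families whose quotient $E\dashrightarrow T$ has the least dimension \cite[IV.4]{Ko96}, and put $\kappa=k(T)$. Every short family is contracted. Two general points of a general fibre are joined by a chain of boundedly many free curves from our families, and such a chain can be smoothed. So \eqref{eq:fibre} holds by \cite[V.2.9]{Ko96}.

Let $U$ be a reduced divisor on a good model $E'$, consisting of lc places that are not horizontal. We claim that $L(E')H-NU$ is pseudo-effective for every constant $N$. Put $\Delta=(1-\epsilon)(B_{E'}-U)$ for a constant $\epsilon>0$. Then $(E',\Delta)$ is $\frac\epsilon n$-lc and
$$K_{E'}+\Delta\equiv\epsilon K_{E'}-(1-\epsilon)U.$$
Suppose that its threshold $\lambda$ exceeds $\epsilon L(E')$. Then the curves in $F_0$ are short, so $F_0$ lies in a fibre over $T$ and does not meet $U$. Thus the big divisor $\epsilon K_{E'}+\lambda H$ is trivial on $F_0$, which is impossible. So $\lambda\leq\epsilon L(E')$, and the claim follows by taking $\epsilon$ small.

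\textbf{Step 3: many places close to $v$.} Apply Lemma \ref{lem:lift} to $u$, with a bounded height $\chi$ and a large $C_0$, and let $w$ be the resulting place. Let $Y\to X$ extract $E_0$, and let $q$ be the centre of $w$ on $Y$. Then $w(E_0)=\inf w(g)/v(g)=\chi$. This number has unbounded denominator, so $E_0$ has unbounded Cartier index at $q$.

By Lemma \ref{lem:sections}, choose coordinates $z_0,\dots,z_{d-1}\in R$ at $v$ of value $\mu\asymp L$, and $z_d\in R$ of value $\mu+1$. On $Y$, the divisor $D_0=\Div z_0-\mu E_0$ is effective and $w(D_0)$ is bounded. The $d$ functions $z_j/z_0$ have poles bounded by $D_0$. These functions and their bracket have bounded values at $w$, by the equality in Lemma \ref{lem:lift}. By Lemma \ref{lem:bracket} we get coordinates at $w$ with bounded values and with poles bounded by $CD_0$.

So $w$ is a bounded multiple of a prime place. Taking monomials of value zero in these coordinates shows that this prime place is tame on $Y$. Apply Lemma \ref{lem:tame} at $q$, with the pullback of $P$. We get distinct places $S_1,S_2,\dots$ with $S_j(P)\leq C$ and $S_j\leq C_jw$ on $\mathcal O_{Y,q}$. Applying the last inequality to $\Div g-v(g)E_0$ gives constants $C_j'$ with
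\begin{equation}\label{eq:near}
S_j(E_0)\,v\leq S_j\leq\big(S_j(E_0)+C_j'/L\big)\,v\quad\text{on }R.
\end{equation}

\textbf{Step 4: a long horizontal branch.} By the diagonal principle, there is an unbounded $J$ such that $S_1,\dots,S_J$ are defined, are distinct, and satisfy $S_j(P)\leq C$. Let $U$ be the sum of the non-horizontal prime divisors over $E$ that underlie their branches. By Step 2 and the diagonal principle, $CLH-NU$ is pseudo-effective for some unbounded integer $N$. Apply Lemma \ref{lem:sections} with the scale $CL$ and with $G=NU$, and form the cells over $\kappa$.

There is an index $b$ such that $\bar S_j(\bar z_b)=\min_l\bar S_j(\bar z_l)$ for infinitely many constants $j$. We keep only the $S_j$ with this property. Choose a cone $\mathcal N$, whose closure contains the $b$-th axis, on which each $S_j$ has a minimal branch $\nu^j$. Then $\nu^j$ satisfies (b) of Lemma \ref{lem:rounding}.

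Let $j$ be a constant, and let $\bar f$ be a monomial with exponent in $\mathcal N$. By \eqref{eq:near}, the height of $\nu^j$ is at least $S_j(E_0)$, and
$$\nu^j(\bar f)\leq\big(S_j(E_0)+C_j'/L\big)\deg\bar f.$$
On the other hand, $D(\bar f)$ has order at least $N\deg\bar f/\mu$ along every component of $U$. So $\nu^j$ is horizontal.

Distinct $S_j$ have distinct $\nu^j$. Indeed, if two of them had the same branch, we could choose common lifts $f_1,\dots,f_d$ as in Step 1 of Lemma \ref{lem:rounding}. Lemma \ref{lem:rees} (4) would then show that the two places are equal.

The numbers $\ell(\nu^j)=S_j(P)$ lie in $[0,C]$. The cells contain only boundedly many lattice points at which $\ell$ and $|\cdot|$ are below given constants. So no constant bounds all the $|\nu^j|$. By the diagonal principle, there is $j\leq J$ such that $\nu^j$ is horizontal and $|\nu^j|$ is unbounded. Lemma \ref{lem:rounding} now gives $v'$.

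Let $X'\to X$ extract $v'$, and let $S'$ be the multiple of the exceptional divisor with $v'(S')=1$. As $-S'$ is ample over $X$, we have $v(S')\geq(\rho+O(1/L))^{-1}$. Put $D=\Div z_0-\min_jv'(z_j)\,S'$. This divisor is effective, it bounds the poles of the $z_j/z_0$, and
$$v(D)\leq\mu-\frac{\rho\mu-O(1)}{\rho+O(1/L)}=O(1).$$
So $v$ is tame on $X'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:germs}]
Take a counterexample with the least $d$. Extending the ground field and taking a small $\Q$-factorialisation, we may assume that $x$ is closed.

\textbf{Step 1.} We reduce to the case in which
\begin{equation}\label{eq:unique}
w(P)\geq a\quad\text{for every prime place $w\neq v$ centred at $x$.}
\end{equation}
This reduction follows \cite{Ji21,HL22}. Add to $P$ a positive multiple of $\Lambda$, so small that still $v(P)<a$. Then only finitely many prime places $S_j$ centred at $x$ have $S_j(P)<a$. Extract them, and run an MMP over $X$ on $\Phi=\sum(a-S_j(P))S_j$. This MMP contracts $\Phi$. Stop after its first divisorial contraction. Replace $v$ by the divisor just contracted, $x$ by its centre, and $P$ by the pullback of $P$ plus the pushdown of $\Phi$.

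The new coefficients of $P$ are equal to $a$, and no value $w(P)$ has decreased. The last contraction is $\Phi$-negative, so $v(P)<a$. Thus we have a counterexample satisfying \eqref{eq:unique}. Its point is closed, by the minimality of $d$.

\textbf{Step 2.} A \emph{modification} is a germ $(X'\ni x',\Lambda',P',v)$, with $(X',\Lambda')$ crepant over $(X,\Lambda)$, such that
\begin{itemize}
\item $P'$ is at most the pullback of $P$,
\item each coefficient of $P'$ is $0$, $a$, or a coefficient of $P$, and
\item $v(P')=a-o(1)$.
\end{itemize}
Suppose that a modification has a place $v'$, not proportional to $v$, with $v'(P')\leq a+o(1)$ and $\frac14v\leq v'\leq Cv$ on $\mathcal O_{X',x'}$. Then $v'(P)\leq a+o(1)$. By \eqref{eq:unique}, $v'$ is prime and $v'(P)\geq a$. Extract it as a divisor $S$. Then $1/C\leq v(S)\leq4$. So giving $S$ the coefficient $a$ produces another modification.

By Lemma \ref{lem:wild}, there is therefore a modification on which $v$ is tame. Consider the modifications that dominate it, and among them those for which $x'$ has the least codimension $d'$. By Lemma \ref{lem:degree}, $\deg v$ is bounded on each of these. By the diagonal principle, the numbers $\lim\deg v$ are bounded and attain their supremum, which is positive by tameness. Choose a modification that attains it.

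\textbf{Step 3.} We claim that Cartier indices at $x'$ are bounded. If not, Lemma \ref{lem:tame} gives a place $v'$ as in Step 2, and we extract it as $S$. The codimension of the centre of $v$ is still $d'$. Every function of value $\mu$ at $v$ vanishes to order at least $\mu/4$ along $S$. For divisible $\mu$, division by a local equation of $\frac\mu4S$ embeds the piece of degree $\mu$ of the old graded ring into the piece of degree $\mu(1-v(S)/4)$ of the new one. So $\deg v$ is multiplied by at least $(1-\frac1{4C})^{-(d'-1)}>1$. This contradicts our choice and proves the claim.

Write $P'=\sum p_jD_j$, where the $D_j$ are the components of $\Lambda'$ through $x'$. As $v$ is tame, the local ring contains coordinates $z$ at $v$ of bounded values. Since $\Div\{z\}\geq n\Lambda'$, the numbers $v(D_j)$ are bounded. By the claim they have bounded denominators, so they are constants. Each $p_j$ is at least its limit. Hence $v(P')\geq\lim v(P')=a$. But $v(P')\leq v(P)<a$, a contradiction.
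\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:special}]
Minimal log discrepancies are at most $d$ by \cite[Corollary 1.4]{La26}. So the theorem follows from Theorem \ref{thm:germs} and Lemma \ref{lem:reduction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $1\in I$ and, passing to a dlt model, that $X$ is $\Q$-factorial and klt. Let $E_0$ compute $a=\mld_x(X,B)\in(0,\epsilon_0]$. By the DCC we may assume that $E_0$ is exceptional. Let $Y\to X$ extract it. Then $(Y,B_Y+(1-a)E_0)$ is lc. If $\epsilon_0$ is small in terms of $d$ and $I$, then $(Y,B_Y+E_0)$ is lc by \cite{HMX14}. The divisor $-(K_Y+B_Y+E_0)$ is ample over $X$, so $E_0$ is weakly special. Now apply Theorem \ref{thm:germs} and Lemma \ref{lem:reduction}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
By Theorem \ref{thm:main}, some interval $[\epsilon',\epsilon)$ contains no minimal log discrepancy of such a pair.
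\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flips}]
Call a divisor \emph{active} at step $i$ if its centre lies in the $i$-th flipping locus and its log discrepancy for $(X_i,B_i)$ is at most $\epsilon_0$. Log discrepancies do not decrease and the first pair is klt, so only finitely many divisors are ever active. After removing finitely many steps, each of them is active infinitely often.

Suppose that one remains, and let $m_i$ be the least of their log discrepancies at step $i$. A divisor attaining $m_i$ keeps this log discrepancy until it is next active. At that step it computes the minimal log discrepancy at its centre. The sequence $m_i$ is non-decreasing and is not eventually constant. This contradicts Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[Al93]{Al93} V. Alexeev, \emph{Two two-dimensional terminations}, Duke Math. J. \textbf{69} (1993), 527--545.

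\bibitem[Am06]{Am06} F. Ambro, \emph{The set of toric minimal log discrepancies}, Cent. Eur. J. Math. \textbf{4} (2006), 358--370.

\bibitem[Bi21]{Bi21} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021), 347--405.

\bibitem[Bi23a]{Bi23a} C. Birkar, \emph{Geometry of polarised varieties}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{137} (2023), 47--105.

\bibitem[Bi23b]{Bi23b} C. Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. D. Hacon and J. M\textsuperscript{c}Kernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BC24]{BC24} C. Birkar and B. Chen, \emph{Singularities on vertical $\epsilon$-log canonical Fano fibrations}, arXiv preprint, December 2024.

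\bibitem[BL26]{BL26} H. Blum and Y. Liu, \emph{Valuative independence for Calabi--Yau varieties}, arXiv:2604.27890.

\bibitem[Bo97]{Bo97} A. Borisov, \emph{Minimal discrepancies of toric singularities}, Manuscripta Math. \textbf{92} (1997), 33--45.

\bibitem[De71]{De71} P. Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{40} (1971), 5--57.

\bibitem[HMX14]{HMX14} C. D. Hacon, J. M\textsuperscript{c}Kernan and C. Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. \textbf{180} (2014), 523--571.

\bibitem[HL22]{HL22} J. Han and J. Liu, \emph{On termination of flips and exceptionally non-canonical singularities}, arXiv preprint, 2022.

\bibitem[HLL22]{HLL22} J. Han, J. Liu and Y. Luo, \emph{ACC for minimal log discrepancies of terminal threefolds}, arXiv:2202.05287.

\bibitem[HLS19]{HLS19} J. Han, J. Liu and V. V. Shokurov, \emph{ACC for minimal log discrepancies of exceptional singularities}, arXiv:1903.04338.

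\bibitem[Ji21]{Ji21} C. Jiang, \emph{A gap theorem for minimal log discrepancies of noncanonical singularities in dimension three}, J. Algebraic Geom. \textbf{30} (2021), 759--800.

\bibitem[Ka23]{Ka23} M. Kawakita, \emph{Minimal log discrepancies on smooth threefolds}, arXiv preprint, 2023.

\bibitem[Ko92]{Ko92} J. Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque \textbf{211}, 1992.

\bibitem[Ko96]{Ko96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KK10]{KK10} J. Koll\'ar and S. J. Kov\'acs, \emph{Log canonical singularities are Du Bois}, J. Amer. Math. Soc. \textbf{23} (2010), 791--813.

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[La26]{La26} A. Landi, \emph{Minimal log discrepancies are lower semicontinuous and bounded}, arXiv:2611.30971.

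\bibitem[Mo21]{Mo21} J. Moraga, \emph{Minimal log discrepancies of regularity one}, arXiv preprint, 2021.

\bibitem[OA26]{OA26} OpenAI, \emph{Bounded klt complements for Fano contractions}, preprint, September 2026, github.com/openai/math.

\bibitem[Sh04]{Sh04} V. V. Shokurov, \emph{Letters of a bi-rationalist. V. Minimal log discrepancies and termination of log flips}, Proc. Steklov Inst. Math. \textbf{246} (2004), 315--336.

\bibitem[XZ21]{XZ21} C. Xu and Z. Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. \textbf{9} (2021), 149--176.

\bibitem[Zh24]{Zh24} Z. Zhuang, \emph{On boundedness of singularities and minimal log discrepancies of Koll\'ar components, II}, Geom. Topol. \textbf{28} (2024).

\end{thebibliography}
\end{document}
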